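\documentclass[11pt]{article}
\usepackage{latexsym,amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{rmrk}{Remark}[section]
\newenvironment{prf}{{\em Proof:}}{\hfill{$\Box$}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\js}{\langle s\rangle}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}

\title{\bf Anomalous Dissipation for the 3D Primitive Equations
with Vanishing Viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
 We prove that the 3D viscous Primitive Equations exhibit anomalous
 dissipation, the phenomenon postulated by the ``zeroth law'' of turbulence.
 When the viscosity is horizontal, or when it is full and the velocity is
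 periodic in the vertical variable, we obtain it in both classical forms.
 Unforced solutions with one fixed analytic initial value lose a definite
 amount of energy in finite time as the viscosity tends to zero. One fixed
 trigonometric force sustains uniformly bounded stationary solutions whose
 dissipation rate stays away from zero. For the full system with temperature,
 stress-free boundary conditions and all four dissipation coefficients of the
 same order, we construct stationary solutions, hence points of the global
 attractor, which dissipate both kinetic energy and temperature variance
 anomalously. They are driven only by heat sources, which are bounded in $C^k$
 for any prescribed $k$.
\end{abstract}

\section{Introduction}
\label{s:intro}

 Let $\T=\R/2\pi\mathbb{Z}$ and $\Omega=\T^2\times(0,h)$. In this layer the
 viscous Primitive Equations (PEs) of the ocean and the atmosphere consist of
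 the following laws.

\noindent{\em Horizontal momentum:}
\begin{equation}
\label{e:v}
 v_t+(v\cdot\nabla)v+wv_z+\nabla p+fv^\bot=\nu_1\Delta v+\mu_1v_{zz}+R;
\end{equation}
{\em Hydrostatic balance and incompressibility:}
\begin{equation}
\label{e:hs}
 p_z+\theta=0,\qquad \nabla\cdot v+w_z=0;
\end{equation}
{\em Temperature:}
\begin{equation}
\label{e:t}
 \theta_t+v\cdot\nabla\theta+w\theta_z=\nu_2\Delta\theta+\mu_2\theta_{zz}+Q.
\end{equation}
 Here $v=(v_1,v_2)$ and $w$ are the horizontal and vertical velocities,
 $v^\bot=(-v_2,v_1)$, and $\nabla$, $\Delta$ act in $(x,y)$ only. The Coriolis
 parameter $f$ is constant. The force $R$ and the heat source $Q$ do not
 depend on time. The lids are rigid: $w=0$ at $z=0$ and $z=h$. In addition, we
 impose either the stress-free, isothermal conditions
\begin{equation}
\label{e:S}
 v_z=0,\quad\theta=0\qquad\mbox{at } z=0,h,
\end{equation}
 or, for a homogeneous fluid,
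\begin{equation}
\label{e:P}
 v\mbox{ is $h$-periodic in $z$},\qquad\theta\equiv0,\quad Q=0.
\end{equation}
 We allow $\mu_1=0$. In that case $v$ needs no boundary condition on the lids,
 and solutions satisfying \eqref{e:P} are ordinary solutions of the PEs with
 horizontal viscosity studied in \cite{clt:16,clt:17,hsw}.

 The analysis of the PEs goes back to Lions, Temam and Wang \cite{ltw}. Strong
 solutions exist for all time \cite{ct,kob,kz}. Ju \cite{j:07} constructed their
 global attractor. Its dimension was shown to be finite by Chueshov \cite{chu}
 for periodic boundary conditions, by Ju and Temam \cite{jt} in a cylinder, and
 by Ju \cite{j:15} under the sole assumption $Q\in L^2$.

 These theorems concern fixed viscosities. The physical count of degrees of
 freedom with which attractor dimensions are compared, see \cite{cfmt},
 concerns the limit of small viscosity $\nu$. It rests on Kolmogorov's
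 hypothesis \cite{kol} that flows of bounded energy, under smooth data, keep
 dissipating energy at a rate which does {\em not} tend to zero with $\nu$.
 This is called anomalous dissipation, or the zeroth law of turbulence. Since
 the PEs are globally regular, it is natural to ask whether they have such
 flows, and whether their attractors contain them. This article answers both
 questions affirmatively.

 For the 3D Navier--Stokes equations, anomalous dissipation was obtained by
 Bru\`e and De Lellis \cite{bd}; see also \cite{bccds,che,js}. In these
 constructions the forces depend on $\nu$, and their uniform bounds are below
 the Lipschitz class. For the inviscid PEs, smooth solutions can blow up
 \cite{cint,wong}, conditions of Onsager type for energy conservation are
 known \cite{bmt:1}, and generalized weak solutions have been built by convex
 integration \cite{bmt:2}. These results do not decide whether viscous
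 solutions lose energy in the limit. We know of no earlier example of
 anomalous dissipation for the PEs with smooth data.

 Our three main results are the following.
\begin{itemize}
\item
 Under \eqref{e:P}, with no force and with any $f$, there are analytic initial
 data, {\em independent of the viscosities}, for which
 $\nu_1\int_0^T\|\nabla v\|_2^2\,dt$ stays away from zero as
 $(\nu_1,\mu_1)\to0$ in any manner (Theorem~\ref{t:decay}).
\item
 Under \eqref{e:P}, with $f=0$, one explicit force, {\em independent of the
 viscosities}, has uniformly bounded stationary solutions for which
 $\nu_1\|\nabla v\|_2^2$ stays away from zero (Theorem~\ref{t:fixed}).
\item
 Under \eqref{e:S}, with $f=0$, $R=0$ and all four coefficients of order
 $\nu$, there are heat sources bounded in $C^k$ whose attractors contain
 uniformly bounded stationary solutions for which both $\nu_1\|\nabla v\|_2^2$
 and $\nu_2\|\nabla\theta\|_2^2$ stay away from zero (Theorem~\ref{t:main}).
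\end{itemize}

 The first two results come from an exact reduction. Velocities whose
 direction makes one uniform turn over the depth form an invariant family,
 governed by a parabolic system without pressure. That system is the rotational
 form of the Navier--Stokes equations with the pressure removed; we recall that
 Larios has studied it as a model in its own right, under the name rotational
 Burgers equation. We analyze its limit with the kinetic formulation of Lions,
 Perthame and Tadmor \cite{lpt}.

 The third result uses no exact reduction. We construct a viscous internal bore
 in a continuously stratified current. The scheme is that of weak shock
 profiles \cite{cn,mp}, and the nonlinear coefficient is the classical one for
 long internal waves \cite{ben}. The new difficulty is that the term
 $w\partial_z$ loses a derivative, which the vanishing vertical viscosity cannot
 recover.

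 All our solutions are independent of $y$. With this symmetry and fixed smooth
 initial data, the unforced Navier--Stokes equations on a torus have no
 anomalous dissipation. The mechanism is therefore a hydrostatic one: $w$ does
 not enter the energy, and it need not stay bounded.

 The article is arranged as follows. Section~\ref{s:pre} contains the notation
 and the reduction. Sections~\ref{s:decay} and \ref{s:fixed} prove the first two
 results. The bore is built in Section~\ref{s:bore} and is used in
 Section~\ref{s:attr} to prove the third. Section~\ref{s:sf} carries the unforced
 result over to \eqref{e:S} when $\mu_1$ is very small, and says what is left
 open.

\section{Preliminaries}
\label{s:pre}

 We write $\|\cdot\|_q$ for $L^q$ norms, and $c$, $C$ for positive constants which
 do not depend on the viscosities. Rescaling $z$ multiplies $w$, $\theta$, $Q$ and
 $\mu_i$ by constants. So we lose nothing by taking $h=2\pi$ in
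 Sections~\ref{s:pre}--\ref{s:fixed} and \ref{s:sf}, and $h=\pi$ in
 Sections~\ref{s:bore} and \ref{s:attr}.

 We use one result from the existence theory, and only in Section~\ref{s:sf}.
 It is due to Cao and Titi \cite{ct}; see \cite{pet} for the periodic layer.

\begin{thrm}
\label{t:ct}
 Let $\nu_1,\mu_1>0$, $R=0$ and $\theta\equiv0$. If $v_0\in H^1(\Omega)$ and
 $\nabla\cdot\int_0^hv_0\,dz=0$, then \eqref{e:v}, \eqref{e:hs}, \eqref{e:S} has a
 unique solution $v\in C([0,T];H^1)\cap L^2(0,T;H^2)$ with $v(0)=v_0$, for every
 $T>0$.
\end{thrm}

 If $f=0$ and $R$ has mean zero, the mean of $v$ is conserved. By the
 {\em global attractor} with a given mean velocity we understand, as usual, the
 union of the complete trajectories with this mean which are bounded in $H^1$.
 It contains every smooth stationary solution with that mean.

 We identify $\R^2$ with $\mathbb{C}$, so that $v^\bot=iv$, and put
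 $\curl v=\partial_xv_2-\partial_yv_1$.

\begin{lemm}
\label{l:red}
 Let $\Psi(x,y,t)$ be a smooth solution of
\begin{equation}
\label{e:red}
 \Psi_t+i(\curl\Psi+f)\Psi=\nu_1\Delta\Psi-\mu_1\Psi+F .
\end{equation}
 Then
\[ v=e^{iz}\Psi,\qquad w=\curl\Psi-\curl v,\qquad p=-\tfrac12|\Psi|^2 \]
 solves \eqref{e:v}, \eqref{e:hs}, \eqref{e:P} with $R=e^{iz}F$, and $w=0$ on the
 lids. If $f=0$ and $\Psi_x$ is added to the left-hand side of \eqref{e:red}, the
 same holds for $v=1+e^{iz}\Psi$.
\end{lemm}

\begin{prf}
 Clearly $w=0$ at $z=0,2\pi$. Since $v_z=iv$ and $\curl(iv)=\nabla\cdot v$, we
 have $w_z=-\nabla\cdot v$. Moreover,
\[ (v\cdot\nabla)v+wv_z=\tfrac12\nabla|v|^2+i(\curl v+w)v
   =-\nabla p+i(\curl\Psi)v . \]
 So \eqref{e:v} is \eqref{e:red} multiplied by $e^{iz}$. The uniform current only
 adds the term $v_x$.
\end{prf}

 A smooth solution is the only strong solution with its initial value, by the
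 usual energy estimate for a difference (compare \eqref{e:diff} below).

 If $\Psi=a+ib$ does not depend on $y$ and $F=0$, then \eqref{e:red} reads
\begin{equation}
\label{e:1d}
 \Psi_t+i(b_x+f)\Psi=\nu_1\Psi_{xx}-\mu_1\Psi,\qquad x\in\T.
\end{equation}

\begin{lemm}
\label{l:1d}
 Let $\nu_1>0$, $0\ls\mu_1\ls1$, and let $\Psi_0=a_0+ib_0$ be smooth with
 $|\Psi_0|\ls1$. Then \eqref{e:1d} has a global smooth solution with
 $\Psi(0)=\Psi_0$. For $t\ls T$,
\[ |\Psi|\ls1,\qquad \|b_x(t)\|_1\ls C,\qquad
   \min b_0-(|f|+\mu_1)T\ls b\ls\max b_0+(|f|+\mu_1)T. \]
 If $\Phi$ is smooth near the range of $\Psi$, and $\partial_\varphi\Phi$ is its
 derivative with respect to the polar angle, then
\begin{equation}
\label{e:chain}
 \partial_t\Phi(\Psi)+(b_x+f)\,\partial_\varphi\Phi(\Psi)
 =\nu_1\partial_x^2\Phi(\Psi)+O(\nu_1|\Psi_x|^2+\mu_1).
\end{equation}
\end{lemm}

\begin{prf}
 We have $(\partial_t-\nu_1\partial_x^2)|\Psi|^2\ls0$, so $|\Psi|\ls1$. The
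 nonlinear term then grows linearly in $\Psi_x$, and the local smooth solution
 is global. The bounds for $b$ follow from the maximum principle for
\begin{equation}
\label{e:b}
 b_t+ab_x-\nu_1b_{xx}=-fa-\mu_1b .
\end{equation}
 The function $\omega=b_x+f$ solves
 $\omega_t+(a\omega)_x-\nu_1\omega_{xx}=-\mu_1(\omega-f)$, which gives the $L^1$
 bound. Finally, \eqref{e:chain} is the chain rule.
\end{prf}

\section{Anomalous Dissipation without Forcing}
\label{s:decay}

 In this section we prove our first main result.

\begin{thrm}
\label{t:decay}
 Let $f\in\R$, $T>0$ and $R=0$. Suppose $\varphi_0:\T\to(0,\pi/2)$ is smooth,
 $|f|T<\sin\varphi_0<1-|f|T$, and for some $x_0$
\begin{equation}
\label{e:steep}
 \varphi_0'(x_0)\int_0^T\sin(\varphi_0(x_0)-ft)\,dt>1 .
\end{equation}
 For $\nu_1>0$ and $\mu_1\gs0$, let $v$ be the solution of \eqref{e:v},
 \eqref{e:hs}, \eqref{e:P} with
\begin{equation}
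\label{e:v0}
 v(0)=\big(\cos(z+\varphi_0(x)),\,\sin(z+\varphi_0(x))\big).
\end{equation}
 Then $v$ is smooth, $|v|\ls1$, and
\[ \liminf_{(\nu_1,\mu_1)\to(0,0)}\ \nu_1\int_0^T\|\nabla v\|_2^2\,dt>0 . \]
\end{thrm}

\begin{rmrk}
 The hypotheses hold for $\varphi_0=\frac\pi4+\frac1{10}\sin jx$ if
 $|f|T\ls\frac1{10}$ and the integer $j$ is large. The conclusion persists when
 $T$ is increased. So there are analytic examples for every $f$ and every $T$.
\end{rmrk}

\begin{prf}
 By Lemma~\ref{l:red}, $v=e^{iz}\Psi$, where $\Psi$ solves \eqref{e:1d} with
 $\Psi_0=e^{i\varphi_0}$. Suppose that, along a sequence $(\nu_1,\mu_1)\to0$,
\begin{equation}
\label{e:no}
 \nu_1\int_0^T\!\!\int_\T|\Psi_x|^2\,dx\,dt\to0 .
\end{equation}

{\bf Step 1}. We show that a subsequence converges almost everywhere.

 By Lemma~\ref{l:1d}, there are constants $0<\beta_-<\beta_+<1$ such that, for
 small $\mu_1$, $\Psi$ takes its values in
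\[ S=\{a+ib:\ a^2+b^2\ls1,\ \beta_-\ls b\ls\beta_+\}. \]
 Also $b$ is bounded in $L^\infty(0,T;W^{1,1})$ and, by \eqref{e:b}, $b_t$ is
 bounded in $L^\infty(0,T;H^{-2})$. By the Aubin--Lions lemma we may assume that
 $b$ converges a.e. We write its limit as $\sin\varphi$, where
\[ \varphi(t,x)\in J:=[\arcsin\beta_-,\arcsin\beta_+]\subset(0,\pi/2). \]

 Choose a smooth function $\rho$ which vanishes on $[0,(1+\beta_+)/2]$, with
 $0\ls\rho<1$ on $[0,1)$ and $\rho(1)=1$. Put $\Phi=\rho(|\Psi|)$ for $a>0$, and
 $\Phi=0$ for $a\ls0$. This function is smooth near $S$, because
 $|\Psi|\ls\beta_+$ at the points of $S$ with $a=0$. It satisfies
 $\partial_\varphi\Phi=0$ and $\Phi(\Psi_0)=1$. Integrating \eqref{e:chain} and
 using \eqref{e:no}, we get
\[ \sup_{t\ls T}\int_\T(1-\Phi(\Psi))\,dx\to0 . \]
 Along a subsequence, at almost every point, $|\Psi|\to1$ and $a$ is eventually
 positive. Therefore $\Psi\to e^{i\varphi}$ a.e.

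{\bf Step 2}. We derive a linear equation for the limit.

 Let $\zeta\in C_c^\infty(\R)$. Choose a smooth $g$ with $g(\sin\xi)=\zeta(\xi)$
 for $\xi\in J$. On the upper half plane define, in polar coordinates,
\[ \Phi(re^{i\varphi})=\int_0^\varphi g(r\sin\xi)\,d\xi . \]
 Then $\partial_\varphi\Phi=g(b)$, so
 $b_x\,\partial_\varphi\Phi=\partial_x\int_0^bg$. We can thus pass to the limit
 in the weak form of \eqref{e:chain}, initial value included. With
 $X(t,x,\xi)={\bf1}_{\{\xi<\varphi(t,x)\}}$, the result is
\[ \partial_t\int X\zeta\,d\xi+\partial_x\int X\zeta\cos\xi\,d\xi
   +f\int X\zeta'\,d\xi=0 . \]
 Since $\zeta$ is arbitrary, $X$ is a bounded weak solution of
\begin{equation}
\label{e:kin}
 X_t+\cos\xi\,X_x-fX_\xi=0,\qquad X(0)={\bf1}_{\{\xi<\varphi_0(x)\}} .
\end{equation}

{\bf Step 3}. We reach a contradiction.

 The coefficients of \eqref{e:kin} are smooth, so its solution is unique and is
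 given by characteristics. Thus $X={\bf1}_{\{G<0\}}$ a.e., where
\[ G(t,x,\xi)=\xi+ft-\varphi_0\Big(x-\int_0^t\cos(\xi+ft-f\tau)\,d\tau\Big). \]
 On the characteristic issued from $(x_0,\varphi_0(x_0))$ we have $G=0$ and
\[ G_\xi=1-\varphi_0'(x_0)\int_0^t\sin(\varphi_0(x_0)-f\tau)\,d\tau . \]
 By \eqref{e:steep} this is negative for $t<T$ close to $T$. Hence, for $(t,x)$ in
 a non-empty open set, $X$ jumps from $0$ to $1$ as $\xi$ increases. But $X$ is
 non-increasing in $\xi$ by its definition. So \eqref{e:no} is impossible.
\end{prf}

\section{Stationary Solutions for a Fixed Force}
\label{s:fixed}

 We now prove the stationary form of the zeroth law.

\begin{thrm}
\label{t:fixed}
 Let $f=0$ and $R=12\cos x\,(-\sin z,\cos z)$. For all $0<\nu_1\ls1$ and
 $0\ls\mu_1\ls1$, the system \eqref{e:v}, \eqref{e:hs}, \eqref{e:P} has a smooth
 stationary solution $v$ with mean $(1,0)$, such that
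\[ \|v\|_\infty\ls C,\qquad
   \liminf_{(\nu_1,\mu_1)\to(0,0)}\ \nu_1\|\nabla v\|_2^2>0 . \]
\end{thrm}

\begin{prf}
 Write $\nu=\nu_1$ and $\mu=\mu_1$. By Lemma~\ref{l:red}, $v=1+e^{iz}\Psi(x)$ is a
 solution if $\Psi=a+ib$ satisfies
\begin{equation}
\label{e:ode}
 a'-bb'=\nu a''-\mu a,\qquad (1+a)b'=\nu b''-\mu b+12\cos x .
\end{equation}
 We work in the class
\[ a(x+\pi)=a(x),\qquad\int_\T a\,dx=0,\qquad b(x+\pi)=-b(x), \]
 which every term of \eqref{e:ode} respects. The left-hand side is orthogonal to
 $\Psi$ in $L^2$, and the Poincar\'e inequality holds in this class. So Galerkin
 approximation and Brouwer's theorem give a solution in $H^1$, which is smooth
 by \eqref{e:ode}. With $B=\max|b|$, it satisfies
\begin{equation}
\label{e:DD}
 \DD:=\int_\T(\nu|\Psi'|^2+\mu|\Psi|^2)\,dx=12\int_\T b\cos x\,dx\ls48B .
\end{equation}

{\bf Step 1}. We integrate \eqref{e:ode} approximately.

 Let $A$ be the primitive of $a$ with mean zero, and define
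\[ \gamma=\frac1{4\pi}\int_\T b^2\,dx-1,\qquad
   g(\beta)=\frac{\beta^3}6-\gamma\beta . \]
 The first equation gives
\begin{equation}
\label{e:a}
 1+a=\tfrac12b^2-\gamma+\nu a'-\mu A .
\end{equation}
 Inserting this into the second, we find
\[ \big(g(b)-\nu b'-12\sin x-\mu Ab\big)'=-\nu a'b'-\mu ab-\mu b . \]
 The function in parentheses changes sign under $x\mapsto x+\pi$. It is
 therefore bounded by the $L^1$ norm of its derivative. Since
 $\mu\|A\|_\infty+\mu\|b\|_1\ls C\sqrt{\mu\DD}$, it follows that
\begin{equation}
\label{e:relax}
 |g(b)-12\sin x-\nu b'|\ls\eta:=\DD+C(1+B)\sqrt{\mu\DD}.
\end{equation}
 We also record that, by the area formula,
\begin{equation}
\label{e:area}
 \int_{-B}^B\sigma(\beta)\,d\beta\ls\DD,\qquad\mbox{where}\quad
 \sigma(\beta)=\sum_{x:\,b(x)=\beta}\nu|b'(x)| .
\end{equation}

{\bf Step 2}. We prove the uniform bound.

 Every $\beta\in[-B,B]$ is a value of $b$, so
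 $|g(\beta)|\ls\sigma(\beta)+12+\eta$. The function $t^3$ has positive distance
 in $L^1(-1,1)$ from the multiples of $t$. Hence $\int_{-B}^B|g|\gs cB^4$, whatever
 the value of $\gamma$. By \eqref{e:DD} and \eqref{e:area},
 $cB^4\ls C(1+B^{5/2})$. So $B$, $\DD$ and $\gamma$ are bounded. Evaluating
 \eqref{e:a} at the extreme points of $a$ shows that $a$ is bounded too.

{\bf Step 3}. We prove the lower bound.

 Since $\mu\int|\Psi|^2\to0$, it suffices to exclude that $\DD\to0$ along a
 sequence. Suppose it does. Then $\eta\to0$, and we may assume
 $\gamma\to\gamma_0\gs-1$. By \eqref{e:relax}, $g(b)-12\sin x\to0$ in $L^2$.

 Suppose first that $\gamma_0\ls0$. Then $|g(\beta)|\ls7.5+o(1)$ for
 $|\beta|\ls3$, while $12|\sin x|\gs8.4$ on half of $\T$. So $|b|>3$ on a set of
 measure at least $\pi-o(1)$. This gives $\gamma_0\gs5/4$, a contradiction.

 Thus $\gamma_0>0$. Put $\beta_0=\sqrt{2\gamma_0}$ and
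 $\beta_1=\sqrt{2\gamma_0+1}$, and note that $B^2\gs2\gamma+2$. The limiting cubic
 $g_0(\beta)=\beta^3/6-\gamma_0\beta$ satisfies
\[ g_0(\beta_1)>g_0(\beta_0),\qquad g_0(\beta_0)<g_0(-\beta_0),\qquad
   g_0(-\beta_0)>g_0(-\beta_1). \]
 By \eqref{e:area} there are four levels, converging to
 $\beta_1,\beta_0,-\beta_0,-\beta_1$, at which $\sigma\to0$. On some interval of
 length $\pi$, $b$ passes from $B$ to $-B$. So it takes these levels at points
 $x_1<x_2<x_3<x_4$ of that interval. By \eqref{e:relax}, eventually
\[ \sin x_1>\sin x_2,\qquad\sin x_2<\sin x_3,\qquad\sin x_3>\sin x_4 . \]
 Then the sine has both a local minimum and a local maximum in an open interval
 of length at most $\pi$. This is impossible.
\end{prf}

\section{Viscous Bores in a Stratified Current}
\label{s:bore}

 The flows of Lemma~\ref{l:red} do not satisfy \eqref{e:S}. In this section we
 construct a dissipative front which does. Let $h=\pi$ and $f=0$. Fix
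 $\kappa,\kappa'>0$, and suppose that
\begin{equation}
\label{e:visc}
 \nu_1=\nu,\qquad\nu_2=\kappa\nu,\qquad0\ls\mu_1,\mu_2\ls\kappa'\nu .
\end{equation}

 Let $\HH^j$ be the space of pairs $U=(U_1,U_2)$ of functions of $z$ in
 $H^j(\T)$, where $U_1$ is even with mean zero and $U_2$ is odd. Write
 $Ig=\int_0^zg$, and let $\Pi$ subtract the mean in $z$. Define
\[ N=3\sqrt2\cos z+\cos2z,\qquad\theta_*=-IN,\qquad
   \phi=e^{\sqrt2\cos z}\sin z . \]
 Direct differentiation gives $\phi''+N\phi=0$.

 We look for stationary flows with $v=(1+U_1,0)$, $w=-I\partial_xU_1$ and
 $\theta=\theta_*+U_2$. After the surface pressure is eliminated, the equations
 with $R=0$ and $Q=-\mu_2\theta_*''$ become $\mathcal{R}(U)=0$, where
\begin{equation}
\label{e:res}
 \mathcal{R}(U)=LU_x+B(U,U_x)-\nu\Lambda U_{xx}-MU_{zz}.
\end{equation}
 Here $\Lambda={\rm diag}(1,\kappa)$, $M={\rm diag}(\mu_1,\mu_2)$, and
\begin{align*}
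 LV&=(V_1-\Pi IV_2,\ V_2+N\,IV_1),\\
 B(U,V)&=\big(\Pi[U_1V_1-(IV_1)\partial_zU_1],\ U_1V_2-(IV_1)\partial_zU_2\big).
\end{align*}
 Observe that $L-1$ maps $\HH^j$ into $\HH^{j+1}$, whereas $B$ loses one
 derivative in its first argument.

\begin{lemm}
\label{l:lin}
 There are a non-zero multiple $r$ of $(\phi',\phi'')$ and a bounded linear
 functional $\ell$ on $\HH^0$ such that
\[ Lr=0,\qquad\ell(r)=1,\qquad\ell\circ\Lambda^{-1}L=0,\qquad
   \ell(\Lambda^{-1}B(r,r))=2 . \]
 On $\HH^j\cap\ker\ell$, the operator $\Lambda^{-1}L$ has no spectrum on the
 imaginary axis.
\end{lemm}

\begin{prf}
 Put $r_0=(\phi',\phi'')$ and $l(V)=\int_0^\pi(\phi'V_1-\phi V_2)\,dz$. Then
 $Lr_0=0$. Integration by parts gives $l\circ L=0$ and
\[ l(\Lambda r_0)=(1+\kappa)\int_0^\pi\phi'^2>0,\qquad
   l(B(r_0,r_0))=3\int_0^\pi\phi'^3=-2\int_0^\pi N'\phi^3 . \]
 The last quantity is positive, since $-N'=(3\sqrt2+4\cos z)\sin z>0$ on
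 $(0,\pi)$. Take $\ell(V)=l(\Lambda V)/l(\Lambda r)$, with $r$ a suitable positive
 multiple of $r_0$.

 The operator $\Lambda^{-1}L$ is a compact perturbation of $\Lambda^{-1}$, so its
 imaginary spectrum consists of eigenvalues. Let $LV=\sigma\Lambda V$, with
 $\sigma$ imaginary and $V\ne0$. Then $\psi=IV_1$ satisfies
\[ V_2=(1-\sigma)\psi'',\qquad(1-\sigma)(1-\kappa\sigma)\psi''+N\psi=0,\qquad
   \psi(0)=\psi(\pi)=0 . \]
 In particular $\psi\ne0$. Multiplying by $\overline\psi$ and integrating, we see
 that $(1-\sigma)(1-\kappa\sigma)$ is real, so $\sigma=0$. Then $\psi$ is a multiple
 of $\phi$ and $V$ is a multiple of $r$, which is not in $\ker\ell$.
\end{prf}

\begin{thrm}
\label{t:bore}
 Let $n\gs10$ be an integer. For all small $\nu$ and all coefficients satisfying
 \eqref{e:visc}, there is a smooth function $U^\nu(x,z)$ on $\R\times\T$, with
 $U^\nu(x,\cdot)\in\HH^0$, such that
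\begin{gather}
 \|\mathcal{R}(U^\nu)\|_{C^n([-2,2]\times\T)}\ls C\nu^n,\qquad
 \|U^\nu\|_{C^j(\R\times\T)}\ls C\nu^{-j}\quad(0\ls j\ls n),\label{e:b1}\\
 \|U^\nu\|_{C^n(\{|x|\gs1/2\}\times\T)}
 +\int_\R\|U^\nu_x(x,\cdot)\|_{C^n(\T)}\,dx\ls C,\label{e:b2}\\
 \nu\int_{-1}^1\!\int_0^\pi|\partial_xU^\nu_i|^2\,dz\,dx\gs c,\qquad i=1,2.
 \label{e:b3}
\end{gather}
\end{thrm}

\begin{prf}
 Let $m=30n$. Let $P$ be the projection onto the Fourier modes in $z$ of
 frequency at most $\nu^{-1/10}$. Fix $\chi\in C_c^\infty(-3,3)$ with $\chi=1$ on
 $[-2,2]$. We will take
\[ U^\nu=\delta\,PU(s,z),\qquad s=\delta x/\nu, \]
 where $U$ solves
\begin{equation}
\label{e:prof}
 \delta\Lambda U''=LU'+\delta B_P-\delta H .
\end{equation}
 From now on a prime denotes $\partial_s$, and
\[ B_P=PB(PU,PU'),\qquad H=\nu\delta^{-2}\chi(\nu s/\delta)\,MPU_{zz}. \]
 We first choose a constant $K$, specified in Step 3. Then we choose $\delta$
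 small, and finally $\nu$ small. In Steps 1--3, $C$ depends on none of these.

{\bf Step 1}. We collect the linear and bilinear estimates.

 With $\js=(1+s^2)^{1/2}$, put
\[ \|V\|_*=\max_{0\ls j<m}\ \operatorname*{ess\,sup}_{s\in\R}\
   \js^{j+3/2}\|\partial_s^jV(s)\|_{\HH^{m-j}}, \]
 and use the same notation for scalar functions of $s$.

 Let $G$ take values in $\ker\ell$. By Lemma~\ref{l:lin}, the equation
\begin{equation}
\label{e:lin1}
 \delta V'-\Lambda^{-1}LV=G
\end{equation}
 has a unique bounded solution with values in $\ker\ell$. It is the convolution
 of $G$ with a kernel whose norm on each $\HH^j$, $j\ls m$, is at most
 $C\delta^{-1}e^{-c|s|/\delta}$. Hence $\|V\|_*\ls C\|G\|_*$.

 Let $a_0=-\tanh s$, so that $a_0''=2a_0a_0'$. For scalar $G$, the problem
\begin{equation}
\label{e:lin2}
 \alpha''-2(a_0\alpha)'=G,\qquad\alpha(-\infty)=\alpha(0)=0,
\end{equation}
 has the bounded solution
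\[ \alpha(s)=\frac1{\cosh^2s}\int_0^s\cosh^2t\int_{-\infty}^tG(\tau)\,d\tau\,dt . \]
 Its derivative $y=\alpha'$ solves $y'+2y\tanh s=G-2\alpha\cosh^{-2}s$. Each
 $\partial_s^jy$ solves the same equation, with $\partial_s^jG$ plus exponentially
 decaying terms of lower order on the right. Integrating from $s=0$ gives
 $\|\alpha'\|_*\ls C\|G\|_*$.

 Since $H^j(\T)$ is an algebra for $j\gs1$, the Leibniz rule yields
\begin{equation}
\label{e:bil}
 \|B(U,V)\|_*\ls C\Big(\sup_s\|U\|_{\HH^{m+1}}+\|U'\|_*\Big)\|V\|_* .
\end{equation}
 Indeed, $\HH^{m+1}$ is needed only when no $s$-derivative falls on $U$.
 Since $\ell$ is bounded on $\HH^0$, there is no such loss in
\begin{equation}
\label{e:bil0}
 \|\ell(\Lambda^{-1}PB(U,V))\|_*\ls
 C\Big(\sup_s\|U\|_{\HH^1}+\|U'\|_*\Big)\|V\|_* .
\end{equation}

{\bf Step 2}. We solve a modified equation.

 Let $\KK$ be the set of pairs $(\alpha,W)$ which vanish at $s=-\infty$ and satisfy
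\[ \ell(W)=0,\qquad\|\alpha'\|_*\ls\delta^{1/2},\qquad\|W'\|_*\ls\delta^{3/4}. \]
 For such a pair put $a=a_0+\alpha$ and $U=ar+W$. Then
 $\sup_s\|U\|_{\HH^m}+\|U'\|_*\ls C$. On the support of $H$ we have
 $|s|\ls3\delta/\nu$, and $|M|\ls C\nu$. So, for small $\nu$,
\begin{equation}
\label{e:H}
 \|H\|_*+\sup_s\js^{3/2}\|H\|_{\HH^{m+1}}
 \ls C\delta^{-2}\nu^{2-3/2-3/10}\ls\delta .
\end{equation}
 Define the number
\[ \lambda=\min\Big\{1,\ K\big/\sup_s\|PU\|_{\HH^{m+1}}\Big\}. \]
 Let $\tilde\alpha$ be the solution of \eqref{e:lin2} with
\[ G=2\alpha\alpha'+\big[\ell(\Lambda^{-1}(B_P-H))-2aa'\big]. \]
 Let $\tilde W$ vanish at $-\infty$, with $\tilde W'$ the solution of
 \eqref{e:lin1} for
\[ G=\delta(1-r\ell)\Lambda^{-1}(\lambda B_P-H). \]

 By \eqref{e:bil} and the choice of $\lambda$,
 $\|\tilde W'\|_*\ls C(K+1)\delta\ls\delta^{3/4}$. Next, by Lemma~\ref{l:lin},
 $2aa'=\ell(\Lambda^{-1}B(ar,a'r))$. So each term in the square bracket contains
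 $W$, $H$, $(1-P)r$ or $(1-P)B(r,r)$. The last two tend to zero with $\nu$. By
 \eqref{e:bil0} and \eqref{e:H},
 $\|\tilde\alpha'\|_*\ls C\delta^{3/4}\ls\delta^{1/2}$. Thus
 $(\alpha,W)\mapsto(\tilde\alpha,\tilde W)$ maps $\KK$ into itself.

 The set $\KK$ is convex. By the Arzel\`a--Ascoli theorem it is compact in the
 norm $\sup_s\js^{5/4}(|\alpha'|+\|W'\|_{\HH^0})$. The map is continuous in this
 norm, because $P$ has finite rank and the two linear solution operators are
 bounded for this weight as well. Schauder's theorem gives a fixed point. It
 satisfies
\begin{equation}
\label{e:mod}
 \delta\Lambda U''=LU'+\delta\lambda B_P-\delta H
 +\delta(1-\lambda)\,\ell(\Lambda^{-1}B_P)\,\Lambda r .
\end{equation}
 This is an ordinary differential equation in $\HH^m$ with a smooth right-hand
 side, so $U$ is smooth in $s$.

{\bf Step 3}. We recover the lost derivative and show that $\lambda=1$.

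 Put $Y=P\partial_z^{m+1}U$, $q=PU_1$ and $S=\sup_s\|Y\|_2$. The number $S$ is
 finite, because $P$ has finite rank. Applying $P\partial_z^{m+1}$ to
 \eqref{e:mod}, we obtain
\begin{equation}
\label{e:Y}
 \delta\Lambda Y''=Y'+\delta\lambda P\big[qY'-(Iq')Y_z\big]+Z,\qquad
 \|Z\|_2\ls C\js^{-3/2}(1+\delta S).
\end{equation}
 Here $Z$ has four parts. The part coming from $(L-1)U'$ is bounded by
 $C\|U'\|_{\HH^m}$. The commutators coming from $B_P$ are bounded by
 $C\delta\|PU\|_{\HH^{m+1}}\|U'\|_{\HH^m}$, since $I$ gains a derivative. The
 remaining two parts are controlled by \eqref{e:H} and \eqref{e:bil0}.

 Integration by parts in $z$ gives
\[ \int_\T\big[qY'-(Iq')Y_z\big]\cdot Y\,dz
   =\frac12\Big(\int_\T q|Y|^2\,dz\Big)' . \]
 Define
\[ e_1=\int_\T(1+\delta\lambda q)|Y|^2\,dz,\qquad
   e_2=\int_\T\Lambda Y\cdot Y\,dz . \]
 For small $\delta$ both are comparable to $\|Y\|_2^2$. Multiply \eqref{e:Y} by
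 $2Y$ and use $e_2''\gs2\int\Lambda Y''\cdot Y$. This gives
\[ (e_1-\delta e_2')'\ls C\js^{-3/2}(S+\delta S^2). \]
 As $s\to-\infty$ we have $Y\to P\partial_z^{m+1}r$, and $e_2'\to0$ at both
 ends of the line. Therefore
\[ e_1-\delta e_2'\ls C(1+S+\delta S^2)\qquad\mbox{on }\R . \]
 Evaluate this at a maximum point of $e_2$, or along a maximizing sequence
 tending to infinity. We get $S^2\ls C(1+S+\delta S^2)$, and so $S\ls C$ for small
 $\delta$. Hence $\sup_s\|PU\|_{\HH^{m+1}}\ls C_0$, where $C_0$ does not depend on
 $K$, $\delta$ or $\nu$. With $K=C_0$ we have $\lambda=1$, and $U$ solves
 \eqref{e:prof}.

{\bf Step 4}. We return to the variable $x$, with $\delta$ now fixed.

 Apply $P$ to \eqref{e:prof}. For $|x|\ls2$ we find
\[ \mathcal{R}(U^\nu)=\frac{\delta^2}\nu
 \big[(1-P)LU'-L(1-P)U'+\delta(1-P)B(PU,PU')\big]. \]
 The functions $U'$, $LU'$ and $B(PU,PU')$ are bounded in $\|\cdot\|_*$. The
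 operator $1-P$ gains a factor $\nu^{1/10}$ for each spare $z$-derivative, and
 each $x$-derivative costs $\nu^{-1}$. So the $C^n$ norm of the residual is at
 most
\[ C\nu^{-1-n+(m-n-1)/10}\ls C\nu^n . \]
 The other bounds in \eqref{e:b1} and \eqref{e:b2} follow from $\|U'\|_*\ls C$ and
 $U(-\infty)=r$. In particular, for $|x|\gs1/2$ and $1\ls j\ls n$, the derivative
 $\partial_x^jU^\nu$ is $O(\nu^{-j}\js^{-j-1/2})=O(\nu^{1/2})$.

 Finally, the left-hand side of \eqref{e:b3} is at least
 $\delta^3\int_{-1}^1\int_0^\pi|PU_i'|^2\,dz\,ds$. Since
 $U'=a_0'r+O(\delta^{1/2})$ and neither component of $r$ is identically zero,
 this is at least $c\delta^3$.
\end{prf}

\section{Anomalous Dissipation on the Global Attractor}
\label{s:attr}

 We now close the bore up into a periodic flow. As in \cite{j:15}, the heat
 source is the only forcing.

\begin{thrm}
\label{t:main}
 Let $f=0$, $R=0$, and let $k\gs0$ be an integer. For all small $\nu$ and all
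 coefficients satisfying \eqref{e:visc}, there are a smooth heat source $Q$ and a
 smooth stationary solution of \eqref{e:v}--\eqref{e:S}, with mean velocity
 $(1,0)$, such that
\[ \|Q\|_{C^k(\overline\Omega)}+\|v\|_\infty+\|\theta\|_\infty\ls C,\qquad
   \nu_1\|\nabla v\|_2^2\gs c,\qquad\nu_2\|\nabla\theta\|_2^2\gs c . \]
 The constants depend only on $k$, $\kappa$ and $\kappa'$.
\end{thrm}

\begin{prf}
 Let $U^\nu$ be given by Theorem~\ref{t:bore} with $n=k+10$. We take
 $x\in[-\pi,\pi]$ and
\[ v=(u,0),\qquad u=1+\psi_z,\qquad w=-\psi_x, \]
 where $\psi$ is odd and $2\pi$-periodic in $z$. Define the mean stress
\[ \Sigma[\psi](z)=\int_\T(wu-\mu_1u_z)\,dx
   =-\int_\T(\psi_x\psi_z+\mu_1\psi_{zz})\,dx . \]
 It is odd in $z$, and it is additive for functions with disjoint supports
 in $x$.

{\bf Step 1}. We choose $\psi=\psi_1+\psi_2+\psi_3$ so that $\Sigma[\psi]=0$.

 Let $\zeta_1\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$, and put
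 $\psi_1=\zeta_1IU_1^\nu$. Let $\zeta_2\in C_c^\infty(2,\frac52)$ have integral
 $1$, and put $\psi_2=\zeta_2(c_1\sin z+c_2\sin2z)$. We determine $c_1$, $c_2$ by
\[ \int_\T\partial_z^3(\psi_1+\psi_2)\,dx=0\qquad\mbox{at }z=0,\pi . \]
 By \eqref{e:b2}, $c_1$ and $c_2$ are bounded, and
 $\Sigma_0=\Sigma[\psi_1+\psi_2]$ is bounded in $C^{n-2}$.

 For any $\psi$ as above, $\partial_z\Sigma[\psi]=-\mu_1\int\psi_{zzz}\,dx$ on the
 lids, because $\psi_x=0$ there and $\int\psi_{xz}\psi_z\,dx=0$. So $\Sigma_0$ and
 its derivative vanish at $z=0,\pi$. Hence $\Sigma_0/\sin^2z$ is smooth, odd, and
 bounded in $C^{n-4}$. The same is true of
\[ g=\sin z\cdot I(\Sigma_0/\sin^2z). \]
 Take $\zeta_3\in C_c^\infty(\frac52,3)$ with $\int\zeta_3\,dx=0$ and
 $\int(\partial_x\zeta_3)^2dx=1$, and put
\[ \psi_3=\zeta_3\sin z+(\partial_x\zeta_3)\,g . \]
 Then $\Sigma[\psi_3]=-(g_z\sin z-g\cos z)=-\Sigma_0$, as required.

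{\bf Step 2}. We define the temperature and the pressure.

 Let $\theta_1=\zeta_1U_2^\nu$ and
\[ E=\partial_z\big(uu_x+wu_z-\nu u_{xx}-\mu_1u_{zz}\big)-\partial_x\theta_1 . \]
 Then $\int_\T E\,dx=\partial_z^2\Sigma[\psi]=0$. So $\theta_2=\int_0^xE\,dx$ is
 periodic in $x$, and it is odd in $z$. Put $\theta=\theta_*+\theta_1+\theta_2$. By
 construction, the function
\[ uu_x+wu_z-\nu u_{xx}-\mu_1u_{zz}-I\theta_x \]
 does not depend on $z$. Its integral over $\T\times(0,\pi)$ is zero, so it equals
 $-\partial_xp_s$ for a periodic function $p_s(x)$. With $p=p_s-I\theta$, equations
 \eqref{e:v} and \eqref{e:hs} hold with $R=0$. The boundary conditions hold by
 parity.

{\bf Step 3}. We estimate the heat source and the dissipation.

 Define $Q$ by \eqref{e:t}. For $|x|\ls1$, $E$ is the $z$-derivative of the first
 component of $\mathcal{R}(U^\nu)$. Hence $\theta_2=O(\nu^n)$ in $C^{n-1}$ there,
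 and
\[ Q=-\mu_2\partial_z^2\theta_*+\mathcal{R}(U^\nu)_2
   +(u\partial_x+w\partial_z-\nu_2\partial_x^2-\mu_2\partial_z^2)\theta_2 . \]
 By \eqref{e:b1}, $u$ and $w$ are $O(\nu^{-k-1})$ in $C^k$. So $Q=O(\nu)$ in $C^k$
 for $|x|\ls1$.

 For $\frac12\ls|x|\ls\pi$, the functions $\psi$ and $\theta_1$ are bounded in
 $C^{n-4}$, by \eqref{e:b2} and Step 1. So $E$ and $\theta_2$ are bounded in
 $C^{n-8}$, and $Q$ is bounded in $C^{n-10}=C^k$.

 The bounds for $\|v\|_\infty$ and $\|\theta\|_\infty$ are now clear. The lower
 bounds follow from \eqref{e:b3} and the smallness of $\theta_2$ for $|x|\ls1$.
\end{prf}

\begin{rmrk}
 These points of the attractor dissipate far below the Kolmogorov length
 $\nu^{3/4}$. By \eqref{e:b2}, the $j$-th horizontal Fourier coefficient of $v$ is
 $O(1/|j|)$. So the wave numbers $|j|\ls J$ contribute at most $C\nu J$ to
 $\nu_1\|\nabla v\|_2^2$. A horizontal truncation at $J=o(1/\nu)$ therefore
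 captures none of the dissipation in the limit.
\end{rmrk}

\section{The Unforced Problem with Stress-Free Lids}
\label{s:sf}

 We end by extending Theorem~\ref{t:decay} to the boundary conditions
 \eqref{e:S}, when the vertical viscosity is much weaker than the horizontal
 one. Here $h=2\pi$ again.

\begin{thrm}
\label{t:sf}
 Let $f$, $T$ and $\varphi_0$ be as in Theorem~\ref{t:decay}. Let $\tilde v$ be
 the solution given by Theorem~\ref{t:ct} with the initial value \eqref{e:v0}.
 There is a constant $C_1$ such that, if $0<\mu_1\ls e^{-C_1/\nu_1}$, then
\[ \liminf_{\nu_1\to0}\ \nu_1\int_0^T\|\nabla\tilde v\|_2^2\,dt>0 . \]
\end{thrm}

\begin{prf}
 Let $v$ be the solution of Theorem~\ref{t:decay} with the same $\nu_1$ and no
 vertical viscosity. Then $|v|=|v_z|\ls1$. The difference $u=\tilde v-v$
 satisfies
\begin{equation}
\label{e:diff}
\begin{split}
 \frac12\frac d{dt}\|u\|_2^2&+\nu_1\|\nabla u\|_2^2+\mu_1\|u_z\|_2^2\\
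 &=-\int_\Omega(u\cdot\nabla)v\cdot u
   +\int_\Omega\Big(\int_0^z\nabla\cdot u\Big)v_z\cdot u
   -\mu_1\int_\Omega v_z\cdot u_z .
\end{split}
\end{equation}
 After a horizontal integration by parts in the first term, the right-hand side
 is at most $C\|u\|_2\|\nabla u\|_2+C\mu_1\|u_z\|_2$. By the Young and Gronwall
 inequalities,
\[ \nu_1\int_0^T\|\nabla u\|_2^2\,dt\ls C\mu_1Te^{CT/\nu_1}. \]
 This tends to zero if $C_1>CT$, and Theorem~\ref{t:decay} gives the result.
\end{prf}

\begin{rmrk}
 Under \eqref{e:S} with $\mu_1$ comparable to $\nu_1$, we have not proved
 anomalous dissipation without forcing, nor with a heat source independent of
 $\nu$. The sources in Theorem~\ref{t:main} are only bounded in $C^k$, and so
 converge in $C^{k-1}$ along a subsequence. Also, our theorems concern
 particular solutions. We make no claim about their stability or about typical
 trajectories.
\end{rmrk}

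\end{document}
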